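\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4}
\usepackage{amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\spp}{\mathsf{p}}
\allowdisplaybreaks[4]

\begin{document}

\title[TR for instanton partition functions]{Topological recursion for
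instanton partition functions from extended loop equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Nekrasov's instanton partition function for an arbitrary
quiver of unitary gauge groups, in the self-dual $\Omega$-background and
in four, five or six dimensions. Its genus expansion has long been
expected to obey topological recursion on the Seiberg--Witten curve.
Proofs were available for pure gauge theory and for theories engineered
by a toric threefold. We prove the recursion for every quiver at weak
coupling, on a local spectral curve. The argument rests on extended loop
equations, one for each integer $k\geq 1$, which come from attaching a
ribbon of length $k$ to a random partition. They govern a function that
is symmetric in the preimages of $x$. Interpolation in $k$ and expansion
at $k=0$ give the quadratic loop equation. The linear loop equation holds
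along the whole cut and therefore also fixes the holomorphic part of the
differentials, an explicit term caused by fundamental matter. For the
$\mathcal{N}=2^*$ theory the outcome is the Eynard--Orantin recursion on
the Donagi--Witten curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical comments}

Nekrasov \cite{Nek03} expressed the instanton partition function $Z$ of
an $\mathcal{N}=2$ gauge theory with unitary gauge group as a sum over
tuples of partitions. The sum depends on two equivariant parameters. On
the self-dual line $\epsilon_1=-\epsilon_2=\hbar$ one looks for a genus
expansion $\log Z=\sum_g\hbar^{2g-2}F_g$. The leading term is the
Seiberg--Witten prepotential \cite{NO06,NY05}. Nekrasov and Pestun
\cite{NP12} determined the corresponding curves for all quivers of finite
and affine ADE type.

\emph{Topological recursion} (TR) \cite{EO07} turns a spectral curve into
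a family of multidifferentials $\omega_{g,n}$. It is an old expectation
that TR on the Seiberg--Witten curve yields all higher $F_g$ and the
correlators of the gauge theory. The expectation comes from the
remodelling conjecture \cite{BKMP09} and from matrix model descriptions
of instanton sums in the physics literature \cite{Eyn08,KS09,Sul09,DV09}.
These include the $\mathcal{N}=2^*$ theory, which has one massive adjoint
hypermultiplet.

Proofs exist in three situations.
\begin{itemize}
\item Pure $U(1)$ theory is the stationary Gromov--Witten theory of
  $\mathbb{P}^1$. There TR was conjectured in \cite{NS14} and proved in
  \cite{DOSS14}.
\item Five-dimensional theories engineered by a toric Calabi--Yau
  threefold are covered by the proof of the remodelling conjecture
  \cite{EO15,FLZ20}.
\item Pure four-dimensional gauge theory was treated through Whittaker
  vectors of $\mathcal{W}$-algebras in \cite{BBCC24,BCU24}.
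\end{itemize}
Each method needs a special structure. We know of no proof for the
$\mathcal{N}=2^*$ theory, for cyclic quivers, for quivers of type $D$ or
$E$, or for the elliptic theories.

One obstacle is that the model is discrete. Its Dyson--Schwinger equation
\cite{Nek16,BGG17} involves exponentials of the current and is not a
quadratic loop equation. We get around this with a family of
\emph{extended loop equations}. Their name and notation follow the
similar equations which Hock and Wulkenhaar \cite{HW23}
developed for the quartic Kontsevich model out of the solution of the
two-matrix model \cite{CEO06}. One introduces an auxiliary function $H$
that depends on a second variable, and a companion $P$ that is symmetric
in the preimages of $x$. The poles of $P$ are then controlled exactly, and
an expansion in the second variable produces the loop equations. Because
these hold not only near the ramification points, they also determine the
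part of $\omega_{g,n}$ that blobbed topological recursion \cite{BS17}
leaves free. In our setting the second variable is the length $k$ of a
ribbon.

\subsection{Main result}

Fix a finite quiver; loops and multiple edges are allowed. Every node
$\nu$ carries a finite set $\cA_\nu$ of colours, and $\cA$ is the disjoint
union of these sets. Every colour $\alpha$ has a Coulomb parameter
$a_\alpha\in\C$ and every edge $e$ has a mass $m_e\in\C$. Let $\theta$ be
an odd entire function with $\theta'(0)=1$. The choices $\theta(s)=s$,
$\theta(s)=2\sinh\frac{s}{2}$ and a Jacobi theta function correspond to
four, five and six dimensions. For two partitions put
\begin{align*}
N_{\lambda\mu}(s)&=\prod_{(i,j)\in\lambda}
\theta\big(s+\hbar(\lambda_i+\mu^T_j-i-j+1)\big)\\
&\quad\times\prod_{(i,j)\in\mu}
\theta\big(s-\hbar(\mu_i+\lambda^T_j-i-j+1)\big)\;.
\end{align*}
Each node also carries a function $M_\nu$, holomorphic near the $a_\alpha$
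with $\alpha\in\cA_\nu$. It collects the fundamental matter, a possible
Chern--Simons term and the ratio of the coupling of the node to a common
parameter $q$. For a box $\square=(i,j)$ write $x_\square=\hbar(j-i)$. The
instanton partition function is the power series
$Z=\sum_\lambda\wt(\lambda)$ in $q$, where
$\lambda=(\lambda^\alpha)_{\alpha\in\cA}$ runs over tuples of partitions
and
\begin{align}
\wt(\lambda)&=\prod_\nu\prod_{\alpha\in\cA_\nu}
\prod_{\square\in\lambda^\alpha}qM_\nu(a_\alpha+x_\square)\nonumber\\
&\quad\times
\frac{\prod_{e:\nu\to\nu'}\prod_{\alpha\in\cA_\nu,\beta\in\cA_{\nu'}}
N_{\lambda^\alpha\lambda^\beta}(a_\alpha-a_\beta+m_e)}
{\prod_\nu\prod_{\alpha,\beta\in\cA_\nu}
N_{\lambda^\alpha\lambda^\beta}(a_\alpha-a_\beta)}\;.
\label{eq:nekrasov}
\end{align}
We assume that the parameters are generic in the following sense:
$M_\nu(a_\alpha)\neq0$, and $\theta$ does not vanish at the arguments
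$a_\alpha-a_\beta+m_e$ and $a_\alpha-a_\beta$ ($\alpha\neq\beta$) that
occur in \eqref{eq:nekrasov}.

Give each colour its own copy $\C_\alpha$ of the complex plane, with
coordinate $x$. Functions of $x$ live on the disjoint union of these
copies, and $1/(x-x')$ is zero if $x,x'$ lie in different copies. The
current is
\begin{align}
\sJ(x)=\sum_{\square\in\lambda^\alpha}
\Big(\frac{1}{x-x_\square-\frac{\hbar}{2}}
-\frac{1}{x-x_\square+\frac{\hbar}{2}}\Big)\;,\qquad x\in\C_\alpha\;.
\end{align}
We write $\langle\,\cdot\,\rangle$ for the average with weights
$\wt(\lambda)/Z$ and $\langle\,\cdot\,,\dots,\cdot\,\rangle^c$ for
cumulants. Let $\cS(u)=\frac{2}{u}\sinh\frac{u}{2}$ and
$1/\cS(u)=\sum_gs_gu^{2g}$. For $g\geq1$ and $x\in\C_\alpha$,
$\alpha\in\cA_\nu$, put
$u_g(x)=\partial_x^{2g-1}\log M_\nu(a_\alpha+x)$. The symbol $\oint$
denotes $\frac{1}{2\pi\mathrm{i}}$ times the integral over the circles
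$|x|=3\rho$, summed over all colours.

\begin{theorem}\label{thm:main}
For every sufficiently small $\rho>0$ there is $q_0>0$ with the following
properties.

\textup{(a)} One has $\log Z=\sum_{g\geq0}\hbar^{2g-2}F_g$ and
\[
\langle\sJ(x_1),\dots,\sJ(x_n)\rangle^c
=\sum_{g\geq0}\hbar^{2g-2+n}W_{g,n}(x_1,\dots,x_n)\;.
\]
All $F_g$ and $W_{g,n}$ converge for $|q|<q_0$ and $|x_i|>\rho$. Put
\begin{align}
\omega_{g,n}=\Big(W_{g,n}+\frac{\delta_{g,0}\delta_{n,2}}{(x_1-x_2)^2}
-\delta_{n,1}s_g\partial_{x_1}^{2g}\log x_1\Big)dx_1\cdots dx_n\;.
\label{eq:omega}
\end{align}

\textup{(b)} Let $0<|q|<q_0$. For each colour the region $|x|>\rho$ extends
to a surface $\Sigma_\alpha$ on which $x$ has two simple ramification
points, with local involution $\sigma$. Let
$\Sigma=\bigsqcup_\alpha\Sigma_\alpha$. Then $\omega_{0,1}=-\log Y\,dx$,
where $Y$ is holomorphic and non-zero on $\Sigma$ away from $x=\infty$.
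The other $\omega_{g,n}$ continue meromorphically to $\Sigma^n$. The only
pole of $B=\omega_{0,2}$ is a double pole on the diagonal. For $2g-2+n>0$
the poles of $\omega_{g,n}$ lie at the ramification points.

\textup{(c)} For $I=\{\zeta_1,\dots,\zeta_n\}$ and $2g+n\geq2$,
\begin{align}
\omega_{g,n+1}(\zeta_0,I)
&=\sum_{p}\Res_{\zeta\to p}K(\zeta_0,\zeta)
\Big\{\omega_{g-1,n+2}(\zeta,\sigma\zeta,I)\nonumber\\
&\qquad+\sum_{\substack{g_1+g_2=g,\ I_1\uplus I_2=I\\
(g_i,I_i)\neq(0,\emptyset)}}
\omega_{g_1,|I_1|+1}(\zeta,I_1)\,
\omega_{g_2,|I_2|+1}(\sigma\zeta,I_2)\Big\}\nonumber\\
&\quad+\delta_{n,0}\,\phi_g(\zeta_0)\;,
\label{eq:TR}
\end{align}
where $p$ runs over the ramification points and
\begin{align*}
K(\zeta_0,\zeta)&=\frac{\int_{\sigma\zeta}^{\zeta}B(\zeta_0,\cdot)}
{2(\omega_{0,1}(\zeta)-\omega_{0,1}(\sigma\zeta))}\;,&
\phi_g(\zeta_0)&=s_g\,dx_0\oint W_{0,2}(\zeta_0,x)u_g(x)\,dx\;.
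\end{align*}

\textup{(d)} For $g\geq1$ one has
$q\partial_qF_g=\oint x\,\omega_{g,1}+\delta_{g,1}\frac{|\cA|}{24}$. If all
$M_\nu$ are constant, then $\phi_g=0$, and for $g\geq2$
\begin{align}
F_g=c_g+\frac{1}{2-2g}\sum_p\Res_{\zeta\to p}\Phi(\zeta)\,
\omega_{g,1}(\zeta)\;,\qquad d\Phi=\omega_{0,1}\;,
\label{eq:Fg}
\end{align}
with $c_g$ independent of $q$.
\end{theorem}

For the $\mathcal{N}=2^*$ theory the local curve is part of a compact one.
Take one node with $N$ colours, one loop of mass $m$, $\theta(s)=s$ and
$M=1$. Write $\sJ_\alpha$ for the restriction of $\sJ$ to $\C_\alpha$ and
put
\[
A(\xi)=\prod_\alpha(\xi-a_\alpha)\;,\qquad
\check{\sJ}(\xi)=\sum_\alpha\big(\sJ_\alpha(\xi-a_\alpha)
-\sJ_\alpha(\xi-a_\alpha-m)\big)\;.
\]

\begin{theorem}\label{thm:star}
For small $q\neq0$, gluing $N$ slits near the $a_\alpha$ to their
translates by $m$ turns the $\xi$-sphere into a compact Riemann surface
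$C$ of genus $N$, with a holomorphic map $w:C\to\C^*/q^{\mathbb{Z}}$ of
degree $N$. Let $\check\omega_{0,1}=-\log w\,d\xi$, let
$\check\omega_{0,2}$ be the Bergman kernel of $C$ normalised on the cycles
around the slits, and let $\check\omega_{g,n}$ be the differentials that
ordinary TR produces from these data. Then
\begin{align*}
&[\hbar^{2g-2+n}]\langle\check{\sJ}(\xi_1),\dots,\check{\sJ}(\xi_n)\rangle^c\\
&\qquad=\frac{\check\omega_{g,n}}{d\xi_1\cdots d\xi_n}
-\frac{\delta_{g,0}\delta_{n,2}}{(\xi_1-\xi_2)^2}
+\delta_{n,1}s_g\partial_{\xi_1}^{2g}\log\frac{A(\xi_1)}{A(\xi_1-m)}\;.
\end{align*}
For $g\geq2$, $F_g$ is the TR free energy of $C$ up to a term independent
of $q$.
\end{theorem}

The curve $C$ is the one found by Nekrasov and Okounkov \cite{NO06}, who
identify it with the Donagi--Witten curve \cite{DW96}.

Some comments:
\begin{itemize}
\item Our equation for $k=1$ is Nekrasov's \cite{Nek16}. Those for
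  $k\geq2$ are close in spirit to his higher $qq$-characters. The step
  which we believe to be new is to interpolate the whole family in $k$.
  Loop equations of a similar exponential shape occur in Hurwitz theory
  \cite{DKPS23,BDKS24}.
\item Our treatment of an analytic pair interaction through a linear loop
  equation follows the theory of continuous particle systems in
  \cite{BEO15}.
\item The term $\phi_g$ is a blob in the sense of \cite{BS17}. It has the
  shape of the correction in logarithmic TR \cite{ABDKS24}.
\item The results concern the self-dual background and small $q$. We
  identify a compact curve only for two families
  (sec.~\ref{sec:global}), and we do not compute the constants $c_g$.
\end{itemize}

In sec.~\ref{sec:setup} we bring the weight into a normal form and derive
the extended loop equations. Sec.~\ref{sec:expansion} establishes the
genus expansion and its convergence, and sec.~\ref{sec:g0} constructs the
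spectral curve. In sec.~\ref{sec:recursion} we extract the linear and
quadratic loop equations and finish the proof of Theorem~\ref{thm:main}.
Theorem~\ref{thm:star} is proved in sec.~\ref{sec:global}.

\section{Setup}\label{sec:setup}

\subsection{Normal form of the weight}

Let $\Delta_kf(x)=f(x+\frac{k\hbar}{2})-f(x-\frac{k\hbar}{2})$. With
$\cS_k=\cS(k\hbar\partial_x)$ we have $\Delta_kf=k\hbar\,\cS_kf'$. Place
the boxes of $\lambda^\alpha$ at the points $x_\square\in\C_\alpha$ and
define the linear functional
\[
\spp(f)=\spp_\lambda(f)=\sum_{\square\in\lambda}\Delta_1f(x_\square)\;.
\]
Thus $\sJ(x)=\spp\big(\frac{1}{x-\,\cdot}\big)$. Let $|\lambda|$ be the
total number of boxes and $h(\lambda)$ the product of all hook lengths.

\begin{lemma}\label{lem:normal}
There are a holomorphic germ $v(x)$ at the origins $0_\alpha\in\C_\alpha$
and a symmetric holomorphic germ $R(x,x')$, both independent of $\hbar$
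and $q$, such that
\begin{align}
\wt(\lambda)=\frac{q^{|\lambda|}}{\hbar^{2|\lambda|}h(\lambda)^2}
\exp\Big(\sum_{\square\in\lambda}v(x_\square)
+\frac12(\spp\otimes\spp)R\Big)
\label{eq:normal}
\end{align}
and
\begin{align}
u_g(x)=\partial_x^{2g-1}v(x)-\sum_{\beta\in\cA}
\partial_2^{2g-1}R(x,0_\beta)\;.
\label{eq:ug}
\end{align}
\begin{proof}
For single partitions let $V_\lambda=\sum_{(i,j)\in\lambda}t^{j-i}$, and
let $\bar V_\lambda$ be its image under $t\mapsto t^{-1}$. The character
formula \cite[Thm.~2.11]{NY05} on the self-dual line reads
\begin{align*}
&\sum_{(i,j)\in\lambda}t^{\lambda_i+\mu_j^T-i-j+1}
+\sum_{(i,j)\in\mu}t^{-(\mu_i+\lambda_j^T-i-j+1)}\\
&\qquad=V_\lambda+\bar V_\mu+(t-2+t^{-1})V_\lambda\bar V_\mu\;.
\end{align*}
If $\theta(s)\neq0$, put $L(x)=\log\theta(s+x)$ and substitute
$t^n\mapsto L(n\hbar)$. This gives
\begin{align}
\log N_{\lambda\mu}(s)=\sum_{\square\in\lambda}L(x_\square)
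+\sum_{\square\in\mu}L(-x_\square)
-(\spp_\lambda\otimes\spp_\mu)L(x-x')\;.
\label{eq:logN}
\end{align}
The remaining factors are $N_{\lambda\lambda}(0)$. Each equals
$(-\hbar^2)^{|\lambda|}h(\lambda)^2$ times the same factor formed with
$\theta(s)/s$, to which \eqref{eq:logN} applies. This proves
\eqref{eq:normal}.

A factor \eqref{eq:logN} with colours $\alpha,\beta$ adds $L(x)$ to $v$ on
$\C_\alpha$ and $L(-x)$ to $v$ on $\C_\beta$. It adds $-L(x-x')$ to $R$ on
$\C_\alpha\times\C_\beta$ and $-L(x'-x)$ on $\C_\beta\times\C_\alpha$.
These contributions cancel on the right of \eqref{eq:ug}, and only
$\log M_\nu$ is left.
\end{proof}
\end{lemma}

Up to the end of sec.~\ref{sec:recursion} we use only \eqref{eq:normal}.
Theorem~\ref{thm:main} therefore holds for arbitrary germs $v,R$, with
$u_g$ defined by \eqref{eq:ug} and with `all $u_g$ vanish' as the
hypothesis for \eqref{eq:Fg}.

Fix $\rho$ such that $v$ and $R$ are holomorphic near the closed discs of
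radius $3\rho$, and put
\[
(\cR f)(x)=\oint\partial_1R(x,x')f(x')\,dx'\;.
\]
The function $\cR f$ is holomorphic for $|x|\leq3\rho$, and
$\cR\sJ(x)=\spp(\partial_1R(x,\cdot))$. We write $\cR_a$ for $\cR$ acting
on the $a$-th argument.

\subsection{Auxiliary functions}

\begin{definition}
For $k\in\mathbb{Z}$ let
\begin{align}
\sy(x)&=\cS_1^{-1}\Big(\log\frac{x}{\sqrt q}-\frac{v(x)}{2}\Big)
-\hbar\big(1+\tfrac12\cR\big)\sJ(x)\;,&
\sH_k(x)&=\exp\big(k\cS_k\sy(x)\big)\;,
\label{eq:defy}\\
H(k;x)&=\langle\sH_k(x)\rangle\;,&
P(k;x)&=H(k;x)+H(-k;x)\;.\nonumber
\end{align}
\end{definition}

Note that $\sH_{-k}=1/\sH_k$. For $k\geq1$ the series $\sH_k$ is the
expansion in $\hbar$ of a meromorphic function. Indeed,
$k\cS_k\cS_1^{-1}f(x)=\sum_jf(x+j\hbar)$, where $j$ runs from
$-\frac{k-1}{2}$ to $\frac{k-1}{2}$ in unit steps. On $\C_\alpha$ we have
$\sJ=\partial_x\log\Psi$ with
$\Psi(x)=\prod_i\frac{x-\hbar(\lambda^\alpha_i-i+1/2)}{x-\hbar(1/2-i)}$.
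Hence
\begin{align}
\sH_k(x)&=q^{-k/2}\,\sY_k(x)\exp\Big(-\frac12\sum_jv(x+j\hbar)
-\frac12(\Delta_k\otimes\spp)R(x,\cdot)\Big)\;,
\label{eq:Hk}\\
\sY_k(x)&=\frac{\Psi(x-\frac{k\hbar}{2})}{\Psi(x+\frac{k\hbar}{2})}
\prod_j(x+j\hbar)
=\hbar^k(t+1)\cdots(t+k)\prod_{i=1}^L\frac{t-\ell_i}{t+k-\ell_i}\;.
\label{eq:Yk}
\end{align}
Here $L$ is any integer exceeding the length of $\lambda^\alpha$ by at
least $k$, $\ell_i=\lambda^\alpha_i-i+L$ and
$t=\frac{x}{\hbar}+L-\frac{k+1}{2}$.

\begin{proposition}[extended loop equations]\label{prop:extended}
Let $k\geq1$ and $r\leq3\rho$. Every coefficient of the power series
$q^{k/2}P(k;x)$ in $q$ is holomorphic in $|x|\leq r$ for small
$\hbar\neq0$.
\begin{proof}
It suffices to treat $\sum_\lambda\wt(\lambda)(\sH_k+1/\sH_k)$. The set
$\{\ell_i\}$ contains $0,\dots,k-1$, so by \eqref{eq:Yk} all zeros and
poles of $\sY_k$ are simple.
\begin{itemize}
\item The zeros are the points $t=\ell_i$ with $\ell_i+k\notin\{\ell_j\}$.
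  They correspond to the ribbons of length $k$ that can be added to
  $\lambda^\alpha$.
\item The poles are the points $t=\ell_i-k\geq0$ not in $\{\ell_j\}$. They
  correspond to the ribbons that can be removed.
\end{itemize}
Let $\mu$ arise from $\lambda$ by the move $\ell_i\mapsto\ell_i+k$, and
let $x_0$ be the corresponding zero. The new boxes lie at the points
$x_0+j\hbar$, and $\spp_\mu(f)=\spp_\lambda(f)+\Delta_kf(x_0)$. Every pole
of the sum belongs to exactly one such pair $(\lambda,\mu)$, as a pole of
$1/\sH_k^\lambda$ or of $\sH_k^\mu$. We show that the two residues cancel.

Put $\delta=\frac12(\Delta_k\otimes\Delta_k)R(x_0,x_0)$. From
$\sY_k^\mu(x)=\sY_k^\lambda(x)\frac{(x-x_0)^2-k^2\hbar^2}{(x-x_0)^2}$ and
\eqref{eq:Hk} we get
\[
\Res_{x\to x_0}\sH_k^\mu\,dx=-k^2\hbar^2e^{-\delta}\,
(\sH_k^\lambda)'(x_0)\;.
\]
The Frobenius formula
$1/h(\lambda^\alpha)=\prod_{i<j}(\ell_i-\ell_j)/\prod_i\ell_i!$ and
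\eqref{eq:Yk} give
\[
k\hbar\,(\sY_k^\lambda)'(x_0)=\hbar^k\frac{(\ell_i+k)!}{\ell_i!}
\prod_{j\neq i}\frac{\ell_i-\ell_j}{\ell_i+k-\ell_j}
=\pm\hbar^k\frac{h(\mu)}{h(\lambda)}\;.
\]
With \eqref{eq:normal} and \eqref{eq:Hk} this becomes
\[
\frac{\wt(\mu)}{\wt(\lambda)}
=\frac{e^{\delta}}{\big(k\hbar\,(\sH_k^\lambda)'(x_0)\big)^2}\;.
\]
Therefore
$\wt(\mu)\Res\sH_k^\mu\,dx=-\wt(\lambda)/(\sH_k^\lambda)'(x_0)$, which is
the negative of the residue of $\wt(\lambda)\,dx/\sH_k^\lambda$. Both
terms have the same order in $q$.
\end{proof}
\end{proposition}

\subsection{Loop insertion}

The last proof allows $v$ to depend on $\hbar$. Choose points
$x_1,x_2,\dots$ with $|x_j|>r$ and replace $v(x)$ by
\[
v_\epsilon(x)=v(x)+\sum_j\epsilon_j\,\cS_1\frac{1}{(x-x_j)^2}\;,\qquad
\epsilon_j^2=0\;.
\]
This multiplies $\wt(\lambda)$ by
$\exp(\sum_j\epsilon_j\sJ(x_j)/\hbar)$ and adds
$-\frac12\sum_j\epsilon_j(x-x_j)^{-2}$ to $\sy$. From now on $\sy,H,P$ and
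the averages refer to $v_\epsilon$. For a set $I$ of points $x_j$ let
$\epsilon_I$ be the product of the corresponding $\epsilon_j$. Taking the
coefficient of $\epsilon_I$ in a cumulant inserts $\sJ(x_j)/\hbar$ for
each $x_j\in I$.

Let $[\,\cdot\,]_-$ be the part with negative powers of $x$ of a Laurent
expansion on $|x|=r$. On this circle each $q$-coefficient of
$q^{k/2}P(k;x)$ is meromorphic at $\hbar=0$. Proposition~\ref{prop:extended}
thus gives
\begin{align}
\big[q^{k/2}P(k;x)\big]_-=0\qquad(k\geq1)
\label{eq:Ek}
\end{align}
as an identity of formal series in $q$, $\hbar$ and the $\epsilon_j$.

\section{The genus expansion}\label{sec:expansion}

\subsection{Existence}

Let $C_n$ be the $n$-th cumulant of $\sJ$ at $\epsilon=0$. It vanishes at
$q=0$. The coefficient of $q^d\hbar^l$ in $C_n$ is a polynomial in the
$1/x_i$ and is $\mathcal{O}(x_i^{-2})$ in each variable.

\begin{lemma}\label{lem:genus}
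One has $C_n=\sum_{g\geq0}\hbar^{2g-2+n}W_{g,n}$ and
$\log Z=\sum_{g\geq0}\hbar^{2g-2}F_g$, with
$q\partial_qF_g=\oint xW_{g,1}\,dx$.
\begin{proof}
We show $[q^d]C_n=\mathcal{O}(\hbar^{n-2})$ for all $n$, by induction on
$d$. Since $\sJ=\mathcal{O}(\hbar)$ and
$\wt(\lambda)=\mathcal{O}(\hbar^{-2|\lambda|})$, we have
$[q^d]C_n=\mathcal{O}(\hbar^{n-2d})$. So there is a least $e\geq0$ such
that $[q^d]C_n=\mathcal{O}(\hbar^{n-2-e})$ for all $n$. Suppose $e>0$.

Put $\mathsf{G}=\hbar\cS_1(1+\frac12\cR)\sJ$. Multiplying
$q^{1/2}P(1;x)$ by the holomorphic function $e^{v_\epsilon/2}$, we get
from \eqref{eq:Ek}
\begin{align}
\Big[x\langle e^{-\mathsf{G}}\rangle
+\frac{q}{x}e^{v_\epsilon}\langle e^{\mathsf{G}}\rangle\Big]_-=0\;.
\label{eq:E1}
\end{align}
Expand both averages in cumulants. The $m$-th cumulant of $\mathsf{G}$ is
$\mathcal{O}(\hbar^{2m-2})$ at order $q^{d'}$ with $d'<d$, and it is
$\mathcal{O}(\hbar^{2m-2-e})$ at order $q^d$. Hence only the first
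cumulant in the first average contributes to the coefficient of
$q^d\hbar^{-e}\epsilon_I$ in \eqref{eq:E1}. With $n=|I|+1$ and
$f=[q^d\hbar^{n-2-e}]C_n(\,\cdot\,,I)$ this coefficient is
$-[x(1+\frac12\cR)f]_-=-xf$. So $f=0$ for every $n$, which contradicts the
choice of $e$.

Changing the sign of $\hbar$ and transposing all partitions preserves
$\wt$ and changes the sign of $\sJ$. So $C_n$ has parity $(-1)^n$ in
$\hbar$. Finally
$q\partial_q\log Z=\langle|\lambda|\rangle=\hbar^{-1}\oint xC_1\,dx$.
\end{proof}
\end{lemma}

Define $y_{g,m}$ by
\[
[\epsilon_I]\langle\sy(x'_1),\dots,\sy(x'_m)\rangle^c
=\sum_g\hbar^{2g+2m-2}y_{g,m}(x'_1,\dots,x'_m;I)\;.
\]
By \eqref{eq:defy},
\begin{subequations}\label{eq:ygm}
\begin{align}
y_{g,1}(x;I)&=-\big(1+\tfrac12\cR_1\big)W_{g,|I|+1}(x,I)
+\delta_{I,\emptyset}\,s_g\partial_x^{2g}
\Big(\log\frac{x}{\sqrt q}-\frac v2\Big)\nonumber\\
&\quad-\frac{\delta_{g,0}\delta_{|I|,1}}{2(x-x_1)^2}\;,
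\label{eq:yg1}\\
y_{g,m}(\,\cdot\,;I)&=(-1)^m\prod_{a=1}^m\big(1+\tfrac12\cR_a\big)
W_{g,m+|I|}(\,\cdot\,,I)\qquad(m\geq2)\;,
\end{align}
\end{subequations}
where $I=\{x_1\}$ in the last term of \eqref{eq:yg1}. Put
\[
y=y_{0,1}(x;\emptyset)\;,\qquad
G=\big(1+\tfrac12\cR\big)W_{0,1}\;,\qquad
z=e^y=\frac{x}{\sqrt q}\,e^{-v/2-G}\;.
\]
The cumulant expansion of $H$ is
\begin{align}
H(k;x)=\exp\Big(\sum_{m\geq1}\frac{k^m}{m!}\prod_{a=1}^m
\cS(k\hbar\partial_{x'_a})
\langle\sy(x'_1),\dots,\sy(x'_m)\rangle^c\Big|_{x'_a=x}\Big)\;.
\label{eq:Hcum}
\end{align}
It shows that $[\hbar^{2g}\epsilon_I]H(k;x)=z^k\pi_{g,I}(k;x)$, where
$\pi_{g,I}$ is a \emph{polynomial} in $k$. We have $\pi_{0,\emptyset}=1$,
and otherwise
\begin{align}
\pi_{g,I}(k;x)=k\,y_{g,1}(x;I)+\pi^\circ_{g,I}(k;x)\;.
\label{eq:pi}
\end{align}
The remainder $\pi^\circ_{g,I}$ is a polynomial in $k$, in the derivatives
of $y$, and in the diagonal values of the other $y_{g',m}(\,\cdot\,;I')$
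and their derivatives. Only terms with $g'+m-1\leq g$ and $I'\subset I$
occur, and $(g',m,I')\neq(g,1,I)$. All of them satisfy
$2g'+m+|I'|<2g+1+|I|$. We put
\begin{align}
P_{g,I}(k;x)=[\hbar^{2g}\epsilon_I]P(k;x)
=z^k\pi_{g,I}(k;x)+z^{-k}\pi_{g,I}(-k;x)\;.
\label{eq:PgI}
\end{align}

\subsection{Convergence}

Let $\cB_r$ be the Banach algebra of Laurent series that converge
absolutely on the circles $|x|=r$. Let $\cB_r^-$ be the subspace in which
only the powers $x^{-2},x^{-3},\dots$ occur. Define
\[
\cL_qf=\Big[\sqrt q\,e^{v/2}(z-z^{-1})\big(1+\tfrac12\cR\big)f\Big]_-
=\Big[\Big(xe^{-G}-\frac qxe^{v+G}\Big)\big(1+\tfrac12\cR\big)f\Big]_-\;.
\]

\begin{proposition}\label{prop:conv}
There is $q_0>0$ such that all $W_{g,n}$ converge to holomorphic functions
for $|q|<q_0$ and $|x_i|>\rho$, and such that
$\cL_q:\cB_r^-\to x\cB_r^-$ is invertible for $|q|<q_0$ and
$\rho\leq r\leq2\rho$.
\begin{proof}
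At leading order \eqref{eq:E1} reads
\begin{align}
\Big[xe^{-G}+\frac qxe^{v+G}\Big]_-=0\;.
\label{eq:planar}
\end{align}
At $q=0$, $W_{0,1}=0$ the derivative of the left side with respect to
$W_{0,1}$ is $f\mapsto-xf$, an isomorphism $\cB^-_\rho\to x\cB^-_\rho$. The
implicit function theorem gives a solution in $\cB_\rho^-$ that is
holomorphic in $q$. The formal solution vanishing at $q=0$ is unique, so
this solution is $W_{0,1}$.

Now $\cL_0f=xf$, and $\cL_q-\cL_0=\mathcal{O}(q)$ in operator norm,
uniformly in $r\in[\rho,2\rho]$. Choose $q_0$ such that the Neumann series
for $\cL_q^{-1}$ converges for all these $r$.

We proceed by induction on $2g+n$. Let $\rho<r\leq2\rho$. By
\eqref{eq:yg1} and \eqref{eq:pi}, equation \eqref{eq:Ek} for $k=1$
expresses $\cL_qW_{g,|I|+1}(\,\cdot\,,I)$ through earlier functions. That
expression is holomorphic in $|q|<q_0$ and $|x_j|>r$, with values in
$x\cB_r^-$. Applying $\cL_q^{-1}$ shows that $W_{g,|I|+1}$ converges when
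all its arguments have modulus greater than $r$. Let $r$ tend to $\rho$.
\end{proof}
\end{proposition}

This proves Theorem~\ref{thm:main}(a). Let $D$ be the union of the discs
$|x|<2\rho$. Equation \eqref{eq:Ek} now holds between convergent series,
and we conclude:
\begin{align}
\text{for $k\geq1$ and $|x_j|>2\rho$, the function $P_{g,I}(k;x)$ extends
holomorphically to $D$.}
\label{eq:holo}
\end{align}

\section{Solution for genus $g=0$}\label{sec:g0}

\subsection{The spectral curve}

By \eqref{eq:Ek}, $\tau=z+z^{-1}$ extends holomorphically to $|x|<3\rho$.
As $q\to0$, the function $\sqrt q\,\tau$ tends to $xe^{-v/2}$ uniformly on
$|x|=2\rho$, and hence on $\overline D$. We decrease $q_0$ and fix
$0<|q|<q_0$. By Rouch\'e's theorem, each of the equations $\tau=\pm2$ then
has exactly one solution $b_\pm$ in each disc of $D$. It is simple, and
$|b_\pm|<\rho$. For each colour put
\[
x(\zeta)=\frac{b_++b_-}{2}+\frac{b_+-b_-}{4}\big(\zeta+\zeta^{-1}\big)\;,
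\qquad\sigma\zeta=\zeta^{-1}\;,
\]
and
\[
\Sigma^0_\alpha=\{\zeta:|x(\zeta)|<2\rho\}\;,\qquad
\Sigma_\alpha=\Sigma_\alpha^0\cup\{1<|\zeta|\leq\infty\}\;.
\]
Let $\Sigma^0$ be the union of the annuli $\Sigma^0_\alpha$. We identify
the region $|x|>\rho$ with its preimage in $|\zeta|>1$. The ramification
points are $\zeta=\pm1$.

On $D$ we have $\tau^2-4=(\zeta-\zeta^{-1})^2\kappa(x)^2$, with $\kappa$
holomorphic and nowhere zero. For the right sign of $\kappa$,
\[
z=\tfrac12\big(\tau+(\zeta-\zeta^{-1})\kappa(x)\big)\;.
\]
So $z$ continues to a nowhere vanishing function on $\Sigma^0$ with
$z(\sigma\zeta)=1/z(\zeta)$. The zeros of $z-z^{-1}$ are the ramification
points, and they are simple. Near a ramification point we write
$z=\pm e^\eta$, where $\eta$ is a local coordinate centred at that point
and $\eta\circ\sigma=-\eta$.

The function $Y=xe^{-W_{0,1}}=\sqrt q\,z\exp(\frac12v+\frac12\cR W_{0,1})$
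has the properties stated in Theorem~\ref{thm:main}(b). Near a
ramification point,
\begin{align}
\omega_{0,1}(\zeta)-\omega_{0,1}(\sigma\zeta)=-2\eta\,dx\;.
\label{eq:w01}
\end{align}
We call a function on $\Sigma^0$ \emph{even} or \emph{odd} according to its
behaviour under $\sigma$. Even holomorphic functions are holomorphic
functions of $x\in D$.

\begin{lemma}\label{lem:unique}
Let $f\,dx$ be a holomorphic form on $\Sigma$ such that
$f(\zeta)+f(\sigma\zeta)+\cR f=0$ on $\Sigma^0$. Then $f=0$.
\begin{proof}
The function $(1+\frac12\cR)f$ is odd, with at most simple poles at the
ramification points. Its product with $z-z^{-1}$ is even and holomorphic.
Since $f\,dx$ is holomorphic at infinity, $f\in\cB_r^-$ for
$\rho<r<2\rho$. So $\cL_qf=0$, and Proposition~\ref{prop:conv} applies.
\end{proof}
\end{lemma}

\subsection{The bidifferential}

Let $B_0=d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$ on each $\Sigma_\alpha^2$,
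and $B_0=0$ between different colours. It satisfies
$B_0(\zeta_1,\zeta_2)+B_0(\sigma\zeta_1,\zeta_2)=dx_1dx_2/(x_1-x_2)^2$.

\begin{proposition}\label{prop:B}
The difference $B-B_0$ continues holomorphically to $\Sigma^2$, and for
$\zeta_1\in\Sigma^0$
\begin{align}
W_{0,2}(\zeta_1,\zeta_2)+W_{0,2}(\sigma\zeta_1,\zeta_2)+\cR_1W_{0,2}
=-\frac{1}{(x_1-x_2)^2}\;.
\label{eq:lle02}
\end{align}
Moreover $y_{0,2}(\sigma\zeta_1,\sigma\zeta_2;\emptyset)
=y_{0,2}(\zeta_1,\zeta_2;\emptyset)$.
\begin{proof}
First let $|x_2|>2\rho$. By \eqref{eq:holo},
$P_{0,\{x_2\}}(1;x)=(z-z^{-1})\,y_{0,1}(x;x_2)$ is holomorphic in $D$. So
$y_{0,1}(\,\cdot\,;x_2)$ continues to an odd function with at most simple
poles at $\zeta=\pm1$. By \eqref{eq:yg1}, the form $W_{0,2}\,dx_1$ is then
holomorphic in $\zeta_1\in\Sigma$, and \eqref{eq:lle02} holds.

It follows that $\varphi=(B-B_0)(\,\cdot\,,\zeta_2)/dx_2$ is a holomorphic
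form on $\Sigma$ with $\varphi+\sigma^*\varphi=-dU$, where
$U(x)=\oint R(x,x')W_{0,2}(x',x_2)\,dx'$. On the unit circle write
$U=U_0+\sum_{j\geq1}U_j(\zeta^j+\zeta^{-j})$. Comparing Laurent
coefficients gives $\varphi=\sum_jjU_j\zeta^{-j-1}d\zeta$, that is
\[
(B-B_0)(\zeta_1,\zeta_2)=\frac{1}{2\pi\mathrm{i}}\int_{\zeta\in\gamma}
B_0(\zeta_1,\zeta)\oint R(x(\zeta),x')\,W_{0,2}(x',x_2)\,dx'\,dx_2\;.
\]
Here $\gamma$ is a loop in $\Sigma^0$ homotopic to the unit circle that
leaves $\zeta_1$ outside. As $|x'|=3\rho$ and $W_{0,2}$ is symmetric, the
first paragraph shows that $W_{0,2}(x',x_2)\,dx_2$ is holomorphic in
$\zeta_2\in\Sigma$. So the right side is holomorphic on $\Sigma^2$, and
\eqref{eq:lle02} extends by continuation.

Applying $1+\frac12\cR_2$ to \eqref{eq:lle02} gives
\[
y_{0,2}(\zeta_1,\zeta_2;\emptyset)+y_{0,2}(\sigma\zeta_1,\zeta_2;\emptyset)
=-\frac{1}{(x_1-x_2)^2}-\frac12\partial_1\partial_2R(x_1,x_2)\;.
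\]
The right side and $y_{0,2}$ are symmetric. Hence
$y_{0,2}(\sigma\zeta_1,\zeta_2;\emptyset)
=y_{0,2}(\zeta_1,\sigma\zeta_2;\emptyset)$, which is the last claim.
\end{proof}
\end{proposition}

\section{The recursion formula}\label{sec:recursion}

Write $\omega_{g,n}=\Omega_{g,n}\,dx_1\cdots dx_n$. For $g\geq1$ we have
$\cR(\partial_x^{2g}\log x)
=-\sum_\beta\partial_1\partial_2^{2g-1}R(x,0_\beta)$. By \eqref{eq:ug} we
can therefore rewrite \eqref{eq:yg1}, for $2g+|I|\geq2$, as
\begin{align}
-y_{g,1}(x;I)=\big(1+\tfrac12\cR_1\big)\Omega_{g,|I|+1}(x,I)
+\tfrac12\delta_{I,\emptyset}\,s_gu_g'(x)\;.
\label{eq:yOmega}
\end{align}
We prove the following two statements, together with \eqref{eq:TR}, by
induction on $2g+|I|\geq2$.
\begin{enumerate}
\item[(i)] $\omega_{g,|I|+1}$ continues meromorphically to
  $\Sigma^{|I|+1}$, with poles only at the ramification points.
\item[(ii)] $y_{g,1}(\,\cdot\,;I)$ is odd. Equivalently, the \emph{linear
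  loop equation}
  \begin{align}
  \Omega_{g,|I|+1}(\zeta,I)+\Omega_{g,|I|+1}(\sigma\zeta,I)
  +\cR_1\Omega_{g,|I|+1}=-\delta_{I,\emptyset}\,s_gu'_g(x)
  \label{eq:lle}
  \end{align}
  holds on all of $\Sigma^0$.
\end{enumerate}
Fix $(g,I)$ and assume (i) and (ii) for smaller values of $2g+|I|$. Until
the end of the induction step the points of $I$ satisfy $|x_j|>2\rho$.

\subsection{Linear and quadratic loop equations}

\begin{proposition}\label{prop:lle}
The function $y_{g,1}(\,\cdot\,;I)$ continues to an odd meromorphic
function on $\Sigma^0$ with poles only at the ramification points.
\begin{proof}
Consider the functions $y_{g',m}(\,\cdot\,;I')$ that occur in
$\pi^\circ_{g,I}$. Each is multiplied by $(-1)^m$ when $\sigma$ is applied
to all its $m$ arguments. For $2g'+m+|I'|>2$ this follows from (ii), the
symmetry of the cumulants and \eqref{eq:ygm}. For $W_{0,2}$ it follows
from Proposition~\ref{prop:B}. The derivatives of $y=\log z$ are odd too.
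On the diagonal all these functions and their $x$-derivatives have poles
only at $\zeta=\pm1$. Since $\cS$ is even, \eqref{eq:Hcum} gives
\[
\pi^\circ_{g,I}(k;\sigma\zeta)=\pi^\circ_{g,I}(-k;\zeta)\;.
\]
So $E=z\pi_{g,I}^\circ(1;\zeta)+z^{-1}\pi_{g,I}^\circ(-1;\zeta)$ is even.
By \eqref{eq:pi} and \eqref{eq:PgI},
\[
y_{g,1}(\zeta;I)=\frac{P_{g,I}(1;x)-E(\zeta)}{z-z^{-1}}\;,
\]
and the assertion follows from \eqref{eq:holo}.
\end{proof}
\end{proposition}

We now know that $P_{g,I}(k;x)$ is the sum of $z^k\pi_{g,I}(k;\zeta)$ over
the two preimages of $x$. The equations with $k\geq2$ give the quadratic
loop equation. Below, $\sum'$ denotes the restricted sum in \eqref{eq:TR}.

\begin{proposition}\label{prop:qle}
At every ramification point the function
\begin{align}
2\eta\,y_{g,1}(\zeta;I)+y_{g-1,2}(\zeta,\zeta;I)
+{\sum}'\,y_{g_1,1}(\zeta;I_1)\,y_{g_2,1}(\zeta;I_2)
\label{eq:qle}
\end{align}
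is holomorphic.
\begin{proof}
Insert $z=\pm e^\eta$ into \eqref{eq:PgI}. By \eqref{eq:holo},
\begin{align}
e^{k\eta}\pi_{g,I}(k;\zeta)+e^{-k\eta}\pi_{g,I}(-k;\zeta)
\label{eq:interp}
\end{align}
is holomorphic at $\eta=0$ for every integer $k\geq1$. Now $\pi_{g,I}$ is
a polynomial in $k$ with meromorphic coefficients. So every Laurent
coefficient of \eqref{eq:interp} in $\eta$ is a polynomial in $k$. Those
of the negative powers of $\eta$ vanish at all positive integers, hence
identically.

Thus every Taylor coefficient of \eqref{eq:interp} at $k=0$ is holomorphic
at $\eta=0$. By \eqref{eq:Hcum}, the coefficient of $k^2$ is
$[\hbar^{2g}\epsilon_I]\big(\langle\sy\rangle^2
+\langle\sy,\sy\rangle^c\big)$ with $y$ replaced by $\eta$. This is
\eqref{eq:qle}.
\end{proof}
\end{proposition}

\subsection{The residue formula}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)} and \textup{(c)}]
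Abbreviate $\omega=\omega_{g,|I|+1}(\,\cdot\,,I)$. By
Proposition~\ref{prop:lle} and \eqref{eq:yOmega}, $\omega$ is meromorphic
on $\Sigma$, has poles only at the ramification points, and satisfies
\eqref{eq:lle}. We determine its principal parts and its holomorphic part
separately.

\smallskip\noindent
(1) \emph{Principal parts.} Let $T\,dx^2$ be the expression in braces in
\eqref{eq:TR}. By \eqref{eq:yg1} and \eqref{eq:yOmega}, each factor in the
sum $\sum'$ has the form $\Omega=-y_{g_i,1}+e_i$, with $y_{g_i,1}$ odd and
$e_i$ even and holomorphic. The cross terms cancel by the symmetry of the
sum, which therefore equals $\sum'(e_1e_2-y_{g_1,1}y_{g_2,1})$.

For the first term write $W=W_{g-1,|I|+2}$. Equation \eqref{eq:lle}, or
\eqref{eq:lle02} in the case of $W_{0,2}$, gives
\[
\Omega_{g-1,|I|+2}(\zeta,\sigma\zeta',I)=-(1+\cR_2)W(\zeta,\zeta',I)\;.
\]
At $\zeta'=\zeta$ we have $\cR_1W=\cR_2W$. So the right side becomes
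$-y_{g-1,2}(\zeta,\zeta;I)+\frac14\cR_1\cR_2W$, and the last term is
holomorphic.

Proposition~\ref{prop:qle} now shows that
$T-2\eta\,y_{g,1}(\zeta;I)$ is holomorphic at the ramification points. The
form $dx/\eta$ is holomorphic there. With \eqref{eq:w01} we obtain
\begin{align}
\omega(\zeta)=\frac{T\,dx^2}{\omega_{0,1}(\zeta)-\omega_{0,1}(\sigma\zeta)}
+\text{holomorphic}\;.
\label{eq:principal}
\end{align}

\smallskip\noindent
(2) \emph{Holomorphic part.} Since $\omega+\sigma^*\omega$ is holomorphic,
the product of $\omega$ with an even holomorphic function has no residue
at a ramification point. In particular $\omega$ itself has none. Put
\begin{align}
\tilde\omega(\zeta_0)=\sum_p\Res_{\zeta\to p}
\Big(\frac12\int_{\sigma\zeta}^\zeta B(\zeta_0,\cdot)\Big)\omega(\zeta)
=\sum_p\Res_{\zeta\to p}
\Big(\int_p^\zeta B(\zeta_0,\cdot)\Big)\omega(\zeta)\;.
\label{eq:proj}
\end{align}
As $B-B_0$ is holomorphic, $\tilde\omega$ has the same principal parts as
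$\omega$ and no other poles. The term $(x_0-x)^{-2}$ drops out of
$\int_{\sigma\zeta}^\zeta$. So \eqref{eq:lle02} shows that $\tilde\omega$
satisfies \eqref{eq:lle} with right side zero.

The form $\phi_g$ is holomorphic on $\Sigma$. By \eqref{eq:lle02} and
$\oint u_g(x')(x-x')^{-2}dx'=u_g'(x)$, it satisfies \eqref{eq:lle} with
right side $-s_gu_g'$. Lemma~\ref{lem:unique} therefore gives
\[
\omega=\tilde\omega+\delta_{I,\emptyset}\,\phi_g\;.
\]
Inserting \eqref{eq:principal} into \eqref{eq:proj} yields \eqref{eq:TR}.

\smallskip\noindent
(3) \emph{Continuation in the other variables.} By
Proposition~\ref{prop:B} and the induction hypothesis, the right side of
\eqref{eq:TR} is meromorphic on $\Sigma^{|I|+1}$ with poles only at the
ramification points. This proves (i). Then \eqref{eq:TR} and (ii) extend
to all $I$ by analytic continuation, and the induction is complete.
\end{proof}

\subsection{The free energy}

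\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(d)}]
The first formula follows from Lemma~\ref{lem:genus}, \eqref{eq:omega} and
$s_1=-\frac{1}{24}$.

Now let all $u_g$ vanish, so that \eqref{eq:TR} is ordinary TR, and let
$g\geq2$. We use the dilaton equation \cite[Thm.~4.7]{EO07}, whose proof
needs only the recursion near the ramification points. With our signs it
reads
\[
\sum_p\Res_{\zeta\to p}\Phi(\zeta)\,\omega_{g,2}(\zeta,\zeta')
=(1-2g)\,\omega_{g,1}(\zeta')\;.
\]
Even functions do not contribute to such residues, so we may take for
$\Phi$ the odd primitive of $-\eta\,dx$.

The operator $q\partial_q$ inserts $|\lambda|=\hbar^{-1}\oint x\sJ\,dx$
into a cumulant. At fixed $x$ this gives
$q\partial_q\omega_{g,1}=\oint x'\omega_{g,2}(\,\cdot\,,\zeta')$ and
$q\partial_qy=\oint x'\,y_{0,1}(\,\cdot\,;x')\,dx'$. The second identity
says
\[
q\partial_q\Phi(\zeta)=\oint x'\,\frac12\int_{\sigma\zeta}^\zeta
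B(\zeta',\cdot)\;.
\]
Write each residue as an integral over a fixed circle around $b_\pm$ in
the $x$-plane, traversed twice, and differentiate under the integral. By
\eqref{eq:proj} and the dilaton equation,
\[
q\partial_q\sum_p\Res_{\zeta\to p}\Phi\,\omega_{g,1}
=\oint x\,\omega_{g,1}+(1-2g)\oint x\,\omega_{g,1}
=(2-2g)\,q\partial_qF_g\;.\qedhere
\]
\end{proof}

\begin{example}
Take one colour, no edges, $\theta(s)=s$, $a=0$ and $M(x)=-(x+m)$. Then
$Z=\exp(qm/\hbar^2)$, so $F_1=0$. The curve is
$x=q+\gamma(\zeta+\zeta^{-1})$, $Y=q+\gamma\zeta$ with $\gamma^2=qm$, and
$B=B_0$. The residues in \eqref{eq:TR} contribute $-\frac{m}{24(m-q)}$ to
$\oint x\,\omega_{1,1}$, and $\phi_1$ contributes $\frac{q}{24(m-q)}$. The
sum is $-\frac{1}{24}$, as Theorem~\ref{thm:main}\textup{(d)} requires. In
particular the term $\phi_g$ cannot be omitted.
\end{example}

\section{Global spectral curves}\label{sec:global}

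In this section $\theta(s)=s$ and there is one node with $N$ colours. We
identify the disc of colour $\alpha$ with a disc in the $\xi$-plane by
$\xi=a_\alpha+x$, and put
\[
\mathsf{I}(\xi)=\sum_\alpha\sJ_\alpha(\xi-a_\alpha)\;,\qquad
\check Y(\xi)=\prod_\alpha Y_\alpha(\xi-a_\alpha)\;.
\]
Let $\check{\sJ}(\xi)$ be either $\mathsf{I}(\xi)$ or
$\mathsf{I}(\xi)-\mathsf{I}(\xi-m)$. For $(g,n)\neq(0,2)$ let
$\check\omega_{g,n}$ be the corresponding linear combination of shifts of
$\omega_{g,n}$, taken in every argument. Define $\check\omega_{0,2}$ by
forming this combination of $W_{0,2}$ and adding $(\xi_1-\xi_2)^{-2}$. We
take $\rho$ small enough that the discs of radius $3\rho$ around the
$a_\alpha$, and in the second case also around the $a_\alpha\pm m$, do not
meet those around the other $a_\beta$ or around $a_\alpha$ itself.

\begin{lemma}\label{lem:transfer}
Formulae \eqref{eq:TR} and \eqref{eq:Fg} remain true with $\check\omega$ in
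place of $\omega$ throughout, where $\phi_g$ is replaced by the same
linear combination.
\begin{proof}
Formula \eqref{eq:TR} is linear in each of the arguments
$\zeta_0,\zeta_1,\dots,\zeta_n$, so we may form the combination in these,
for points far from the discs. In the integration variable
$\zeta\in\Sigma^0_\alpha$, passing from $\omega$ to $\check\omega$ adds
terms in which $\zeta$ is replaced by a point $x+c$ with $|x+c|>2\rho$.
Such terms are even holomorphic functions times $dx$. They drop out of $K$
and of \eqref{eq:Fg}. They change $\sum'$ by a holomorphic function times
$dx^2$, as in step (1) above.

In the first term of the braces, the mixed contributions add up to
$\Omega(x+c,\zeta,I)+\Omega(x+c,\sigma\zeta,I)$. This is holomorphic by
\eqref{eq:lle} or \eqref{eq:lle02}, and so are the contributions with both
arguments replaced. Since $K\,dx^2$ is holomorphic at the ramification
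points, no residue changes.
\end{proof}
\end{lemma}

\subsection{The $\mathcal{N}=2^*$ theory}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Here $\check{\sJ}(\xi)=\mathsf{I}(\xi)-\mathsf{I}(\xi-m)$ and all $u_g$
vanish. For $\xi=a_\alpha+x$, Lemma~\ref{lem:normal} gives
\begin{align}
e^{v(x)}&=\frac{x^2A(\xi+m)A(\xi-m)}{A(\xi)^2}\;,&
\big(1+\tfrac12\cR\big)\sJ(x)
&=\tfrac12\big(\check{\sJ}(\xi)-\check{\sJ}(\xi+m)\big)\;.
\label{eq:star}
\end{align}
On the other hand
$\check{\sJ}(\xi)+\check{\sJ}(\xi+m)=\mathsf{I}(\xi+m)-\mathsf{I}(\xi-m)$
is holomorphic in $x\in D$.

\smallskip\noindent
(1) \emph{The curve.} Cut the $\xi$-sphere along the segments
$a_\alpha+[b_-,b_+]$ and along their translates by $m$. Attach
$\Sigma^0_\alpha$ by $\xi=a_\alpha+x(\zeta)$ for $|\zeta|>1$ and by
$\xi=a_\alpha+m+x(\zeta)$ for $|\zeta|<1$. The result is a compact surface
$C$ of genus $N$. The form $d\xi$ is meromorphic on $C$. Its zeros are the
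$2N$ points $\zeta=\pm1$, and the local involution there is $\sigma$. Let
$\mathcal{C}_\alpha$ be a loop around the slit at $a_\alpha$.

\smallskip\noindent
(2) \emph{The covering.} Put $w(\xi)=\check Y(\xi)/\check Y(\xi-m)$. It has
no zeros or poles on the cut sphere, $w(\infty)=1$, and
$\check\omega_{0,1}=-\log w\,d\xi$. By \eqref{eq:star},
\[
z^2=\frac{w(\xi)}{q\,w(\xi+m)}\;,
\]
while $w(\xi)w(\xi+m)$ is holomorphic and non-zero for $x\in D$. So $w$ is
$z$ times an even holomorphic function. Its continuation through the slit
is therefore $z^{-2}w(\xi)=q\,w(\xi+m)$. Hence $w$ defines a holomorphic
map $C\to\C^*/q^{\mathbb{Z}}$.

The form $d\log w$ has period $2\pi\mathrm{i}$ on every
$\mathcal{C}_\alpha$. Its periods on the dual cycles are all congruent to
$\log q$ modulo $2\pi\mathrm{i}$. By Riemann's bilinear relations the map
has degree $N$.

\smallskip\noindent
(3) \emph{The bidifferential.} Fix $\xi_2$ far from the discs and write
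$\check\omega_{0,2}(\xi,\xi_2)=f(\xi)\,d\xi\,d\xi_2$. By \eqref{eq:star}
and \eqref{eq:yg1}, the difference $f(\xi)-f(\xi+m)$ is a linear
combination of the odd functions $y_{0,1}(\,\cdot\,;x_2)$. The sum
$f(\xi)+f(\xi+m)$ is holomorphic in $x\in D$. So the continuation of
$f(\xi)$ through the slit is $f(\xi+m)$.

Thus $\check\omega_{0,2}(\,\cdot\,,\xi_2)$ is a meromorphic form on $C$.
Its only pole is the normalised double pole at $\xi_2$. Its periods on the
$\mathcal{C}_\alpha$ vanish because $\sJ=\mathcal{O}(x^{-2})$. These
properties characterise the normalised Bergman kernel.

\smallskip
Lemma~\ref{lem:transfer} now identifies the $\check\omega_{g,n}$ with the
TR differentials of $C$ and gives the statement on $F_g$. The formula for
the cumulants is \eqref{eq:omega}.
\end{proof}

Expanding at $\xi=\infty$ gives the instanton corrections directly. For
$g\geq1$,
\[
\check\omega_{g,1}=-2m\Big(q\partial_qF_g-\frac{N}{24}\delta_{g,1}\Big)
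\frac{d\xi}{\xi^3}+\mathcal{O}(\xi^{-4})\,d\xi\;.
\]

\subsection{Fundamental matter}

Take no edges, let $M$ be a polynomial of degree at most $2N$, and let
$\check{\sJ}=\mathsf{I}$. Then $(1+\frac12\cR)\sJ=\mathsf{I}$ and
$z^2=(-1)^N\check Y^2/(qM)$. It follows that
\[
\check Y+(-1)^N\frac{qM(\xi)}{\check Y}=Q(\xi)
\]
is holomorphic in all discs, and so is a polynomial of degree $N$. This is
the Seiberg--Witten curve. Its $2N$ branch points are the
$a_\alpha+b_\pm$.

By \eqref{eq:lle02}, the form
$\check\omega_{0,2}-\frac12d\xi_1d\xi_2/(\xi_1-\xi_2)^2$ changes sign
across every slit. So $\check\omega_{0,2}$ extends to the hyperelliptic
curve as its normalised Bergman kernel. By Lemma~\ref{lem:transfer}, the
cumulants of $\mathsf{I}$ obey \eqref{eq:TR} on this curve.

\section{Outlook}

We have proved that the self-dual instanton sum of every quiver obeys
topological recursion at weak coupling, with one explicit extra term in
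the presence of fundamental matter. Three questions remain.

The first concerns the global curve of a general quiver. In four
dimensions, let $\mathsf{I}_\nu$ be the total current of the node $\nu$.
Up to its inhomogeneous terms, the linear loop equation says that
continuation through a slit of that node acts by
\[
\mathsf{I}_\nu(\xi)\mapsto-\mathsf{I}_\nu(\xi)
+\sum_{e:\nu\to\nu'}\mathsf{I}_{\nu'}(\xi+m_e)
+\sum_{e:\nu'\to\nu}\mathsf{I}_{\nu'}(\xi-m_e)\;.
\]
This is a simple reflection, so $\Sigma$ should be viewed as a piece of the
cameral curve of \cite{NP12}. We have not written the recursion on the
whole cameral curve. We also expect, but have not shown, that $-c_g$ in
\eqref{eq:Fg} is the perturbative part of the free energy.

The second concerns the general $\Omega$-background. The equation for
$k=1$ persists there \cite{Nek16}. Our proof for $k\geq2$ moves one
particle past others, which relies on the squared Vandermonde determinant
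of the self-dual case.

Finally, Propositions~\ref{prop:lle} and~\ref{prop:qle} use only
\eqref{eq:holo} and the shape of the genus expansion. They may therefore
apply to the convergent discrete ensembles and tiling models of
\cite{BGG17,BGG26}, where the boundary terms of the ribbon move would have
to be estimated.

\end{document}
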